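\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Mf}{\overline{M}_f}
\newcommand{\dS}{\partial\mathfrak{E}}
\newcommand{\cut}{\backslash\!\backslash}
\newcommand{\Nov}[2]{\widehat{\Q #1}^{\,#2}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Homeo}{Homeo}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{mytheorem}{Theorem}
\renewcommand{\themytheorem}{\Alph{mytheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

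\begin{document}

\begin{abstract}
Let $N$ be a closed hyperbolic $3$-manifold and let $M\to N$ be a geometrically finite cover. We prove that every homotopically nontrivial fibration of $M$ over the circle is, up to homotopy, pulled back from a fibration of a finite cover of $N$. This is a relative form of Agol's virtual fibering theorem. The proof also shows that every quasi-Fuchsian surface in $N$ lifts with degree one to a fibered cover, where it is almost transverse to the suspension flow, and that every finitely generated free subgroup of $\pi_1N$ lies in a virtual fiber.

As an application, we determine which hyperbolic surfaces occur as totally geodesic boundary components of end-periodic mapping tori. They are dense in moduli space, which answers a question of Whitfield. We also find arbitrarily large subsurface projections among the fibered finite covers of any given $N$.
\end{abstract}

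\title{Relative virtual fibering and end-periodic mapping tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By Agol's virtual fibering theorem \cite{Ago08,Ago13}, every closed hyperbolic $3$-manifold $N$ has a finite cover which fibers over the circle. The proof passes far down a tower of covers, and a given curve or surface in $N$ may be unwrapped along the way. This paper is about what can be kept intact. Given a subgroup $H<\pi_1N$, we ask for a fibered finite cover whose fundamental group contains all of $H$.

The question leads to surfaces of infinite type. If such a cover exists, then its fibration pulls back to $M=\HH^3/H$, which is therefore the mapping torus of a homeomorphism of a surface, typically a noncompact one. Basic examples are the mapping tori $M_f$ of end-periodic homeomorphisms $f$. Their hyperbolic geometry has been studied by Field--Kim--Leininger--Loving \cite{FKLL23}, Field--Kent--Leininger--Loving \cite{FKeLL23} and Whitfield \cite{Whi24}. Our main theorem says that for geometrically finite $H$ there is no further obstruction, and that the class of the fibration can be prescribed.

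\begin{mytheorem}\label{thmA}
Let $N$ be a closed hyperbolic $3$-manifold, let $M\to N$ be a geometrically finite cover of infinite degree, and let $0\ne\phi\in H^1(M;\Z)$ be the class of a fibration $M\to S^1$. Then $M\to N$ factors through a finite cover $N'$ of $N$ which has a fibration $N'\to S^1$ whose class pulls back to $\phi$.
\end{mytheorem}

An end-periodic mapping torus is the interior of a compact manifold $\Mf$, and in this case we also control the boundary.

\begin{mytheorem}\label{thmB}
Suppose that in Theorem \ref{thmA} the manifold $M$ is an end-periodic mapping torus $M_f$ with its given fibration. Then $N'$ can be chosen so that $\Mf$ embeds in $N'$, with boundary almost transverse, up to isotopy, to the pseudo-Anosov suspension flow.

In particular, if $f$ is strongly irreducible, then $\Mf$ with its metric $s^*$ with totally geodesic boundary embeds \emph{isometrically} in this way in a closed fibered hyperbolic $3$-manifold.
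\end{mytheorem}

Whitfield constructed such isometric embeddings when all boundary components have genus two, and for certain covers of these examples, and asked whether they always exist \cite[\S1.1]{Whi24}.

\subsection{Totally geodesic boundaries}
The cover associated to a quasi-Fuchsian surface $\Sigma$ is $\Sigma\times\R$. This is the mapping torus of a translation of the ladder surface, the surface with exactly two ends, both non-planar. Thus Theorem \ref{thmB} has something to say about every quasi-Fuchsian surface.

\begin{mytheorem}\label{thmC}
Let $\Sigma\to N$ be a closed connected quasi-Fuchsian surface in a closed hyperbolic $3$-manifold. There is a fibered finite cover $N'$ to which $\Sigma$ lifts, up to homotopy, as an embedded surface almost transverse to the suspension flow. Moreover, $N'\cut\Sigma=\Mf$ for an end-periodic homeomorphism $f$ of the ladder surface.
\end{mytheorem}

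It is $\Sigma$ itself that lifts, rather than a finite cover of it, so we keep control of its geometry. Let $\dS(\Sigma)$ be the set of points in the moduli space $\mathcal M(\Sigma)$ which occur as a boundary component of $(\Mf,s^*)$ for some strongly irreducible $f$. Whitfield showed that $\dS(\Sigma)$ contains surfaces of arbitrarily small systole, and asked whether it is dense \cite[Question 1.2]{Whi24}.

\begin{corollary}\label{cor:dense}
Let $\Sigma$ be closed of genus at least two. For $X\in\mathcal M(\Sigma)$ the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $X$ has a totally geodesic isometric immersion in a closed hyperbolic $3$-manifold.
\item $X$ has a totally geodesic isometric embedding in a closed fibered hyperbolic $3$-manifold, almost transverse up to isotopy to the suspension flow.
\item $\partial(\Mf,s^*)=X\sqcup X$ for a strongly irreducible end-periodic homeomorphism $f$ of the ladder surface.
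\item $X\in\dS(\Sigma)$.
\end{enumerate}
The surfaces with these properties are dense in $\mathcal M(\Sigma)$.
\end{corollary}

The density of the surfaces satisfying (i) is a theorem of Fujii--Soma \cite{FS97}.

\subsection{Subsurfaces of virtual fibers}
A geometrically finite subgroup of a fiber group is free. The converse holds virtually.

\begin{mytheorem}\label{thmD}
Let $N$ be a closed hyperbolic $3$-manifold and let $H<\pi_1N$ be a nontrivial finitely generated free subgroup. Then $H$ is the fundamental group of an embedded subsurface of a fiber in a finite cover of $N$. In particular, every closed geodesic of $N$ lifts with degree one to a curve homotopic to a simple curve on a virtual fiber.
\end{mytheorem}

We can also control how the invariant laminations cross such a subsurface. Write $\lambda^\pm$ for the unstable and stable laminations of a closed fiber, $\Lambda^\pm$ for the Handel--Miller laminations of an end-periodic map, and $d_Y$ for subsurface projection distance.

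\begin{mytheorem}\label{thmE}
Let $Y$ be a compact connected surface with nonempty boundary, other than a disk or a pair of pants, and let $K>0$. In Theorem \ref{thmC}, one can arrange that a fiber of $N'$ and the ladder surface both contain $Y$ as an essential subsurface, with
\[d_Y(\lambda^+,\lambda^-)\ge K\qquad\text{and}\qquad d_Y(\Lambda^+,\Lambda^-)\ge K.\]
\end{mytheorem}

Minsky \cite{Min00} proved that a large value of $d_Y(\lambda^+,\lambda^-)$ forces $\partial Y$ to be short, with constants depending on the genus of the fiber. Viaggi \cite{Via25} made these constants effective. Whitfield \cite{Whi24} and Huang--Taylor \cite{HT26} proved analogues for end-periodic maps and for transverse surfaces, with constants depending on the complexity of a core. In Theorem \ref{thmE}, no geodesic is shorter than the systole of $N$. So Minsky's constant cannot be bounded in terms of the topology of $Y$, even among the covers of one manifold. This contrasts with the uniform bound of Minsky--Taylor \cite{MT22} over all fibers of one manifold. Taking $\Sigma$ totally geodesic of genus two shows that the bound on the core characteristic $\chi(f)$ cannot be removed from \cite[Theorem B]{Whi24}.

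\subsection{Motivation from the absolute setting}
Agol's criterion \cite{Ago08} gives a finite cover in which the full preimage of a norm-minimizing surface lies in the closure of a fibered cone. It does not control the degree of the cover over the surface. In the other direction, Landry--Minsky--Taylor \cite{LMT23} embed every atoroidal end-periodic mapping torus in a closed fibered manifold, obtained by doubling with a twist. There the ambient manifold and its metric are outputs of the construction. Theorems \ref{thmA} and \ref{thmB} prescribe both the submanifold and the manifold to be covered. In connection with Theorem \ref{thmD}, we mention that Xu \cite[Theorem 3.2]{Xu26} finds a finite cover in which some closed orbit of one fibration is homotopic into a fiber of another.

Our proofs use the theorems of Agol, Wise and Kahn--Markovic, Kielak's algebraic form of Agol's criterion \cite{Kie20}, and Herrmann's characterization of norm-minimizing surfaces \cite{Her18}. They give no bound on the degree of $N'\to N$.

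\section{Background, terminology and notation}

All manifolds are orientable. Throughout, $N=\HH^3/G$ is a closed hyperbolic $3$-manifold. A \emph{fibration class} is a nonzero integral class induced by a fiber bundle over the circle. The fiber may be disconnected.

\subsection{Kleinian groups}
For $H<G$, let $\Lambda(H)$ and $\Omega(H)$ be the limit set and the domain of discontinuity. From now on, we call $H$ \emph{geometrically finite} if it has infinite index and its \emph{Kleinian manifold}
\[W_H=(\HH^3\cup\Omega(H))/H\]
is compact. Such subgroups are quasiconvex. By tameness and the covering theorem, a finitely generated subgroup of infinite index is either geometrically finite or a virtual fiber group (see \cite{AFW15}). In particular, it is geometrically finite if it is free or if $\Omega(H)\neq\emptyset$. We also identify $W_H$ with a compact core of $\HH^3/H$ whose complement is a product. Such a core is unique up to isotopy.

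\begin{theorem}[Agol \cite{Ago13}, Wise \cite{Wis21}, Minasyan \cite{Min06}]\label{thm:sep}
The group $G$ is virtually special. Every product $H_1\cdots H_k$ of geometrically finite subgroups is closed in the profinite topology of $G$.
\end{theorem}

The case $k=1$ says that geometrically finite subgroups are separable. By Scott's criterion \cite{Sco78}, a compact subset of the cover associated to a separable subgroup embeds in some intermediate finite cover.

A \emph{quasi-Fuchsian disk} is a component of $\Omega(Q)$, for a quasi-Fuchsian closed surface subgroup $Q<G$.

\begin{theorem}[Kahn--Markovic \cite{KM12}; see {\cite[\S4]{BW12}}]\label{thm:KM}
Every point of $S^2$ lies in quasi-Fuchsian disks of arbitrarily small diameter.
\end{theorem}

\begin{observation}\label{obs:cosets}
For geometrically finite $Q,Q'<G$, the elements $g\in G$ with $\Lambda(Q)\cap g\Lambda(Q')\ne\emptyset$ form finitely many double cosets $QgQ'$.
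\end{observation}

Indeed, for such $g$ the two convex hulls come within distance $1$ of each other, and each group acts cocompactly on its hull.

\subsection{Graphs of groups}
A graph of groups is \emph{acylindrical} if there is a bound on the length of a path in its Bass--Serre tree which is fixed by a nontrivial element.

\begin{theorem}[Bestvina--Feighn \cite{BF92}, Kapovich \cite{Kap01}, Wise \cite{Wis21}]\label{thm:comb}
Consider a finite acylindrical graph of virtually special hyperbolic groups, with edge groups quasiconvex in the vertex groups. Its fundamental group is hyperbolic and virtually special.
\end{theorem}

The first two references give hyperbolicity and the quasiconvexity of the edge groups in the whole group. Wise's quasiconvex hierarchy theorem then applies. We recall also that a virtually special group has a finite-index subgroup which is residually finite rationally solvable, or RFRS \cite{Ago08}.

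\subsection{Fibered cones and transverse surfaces}
We identify $H^1(N)$ with $H_2(N)$, and write $x$ for the Thurston norm. The fibration classes are the integral points of finitely many open cones \cite{Thu86}. Each cone has a linear functional $e\le x$, which up to sign is the Euler class of the fibrations, and $e=x$ exactly on the closure of the cone. Each cone also has a pseudo-Anosov suspension flow, whose closed orbits pair nonnegatively with that closure \cite{Fri79}.

Let $F\subset N$ be a closed embedded co-oriented surface whose components have genus at least two. We say that $F$ is \emph{adapted} to a fibration class $\xi$ if $e([F])=|\chi(F)|$, where $e$ belongs to the cone containing $\xi$. Equivalently, $F$ is norm-minimizing and $[F]$ lies in the closure of this cone. Since $e\le x$, a surface is adapted if and only if all of its components are. The preimage of an adapted surface in a finite cover is adapted to the pulled-back class.

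\begin{theorem}[Landry--Minsky--Taylor {\cite[Theorem A]{LMT24}}]\label{thm:LMT}
If $F$ is adapted to $\xi$, then it is \emph{almost transverse} to the suspension flow of $\xi$ up to isotopy. That is, after an isotopy, $F$ is positively transverse to a dynamic blow up $\varphi$ of this flow.
\end{theorem}

The only property of $\varphi$ that we need is that $\xi$ is still represented by a fibration $p\colon N\to\R/\Z$ which increases strictly along its flow lines; see \cite{LMT23}.

\subsection{$\ell^2$-homology and Novikov homology}
We use that $\ell^2$-Betti numbers are preserved by induction from a subgroup, and are multiplied by the index on restriction to a finite-index subgroup \cite{Luc02}. If $F\subset N$ is co-oriented and $V=N\cut F$, we write $\partial_+V$ for the part of $\partial V$ where the co-orientation points outward, and $\partial_-V$ for the rest.

\begin{theorem}[Herrmann {\cite[\S1]{Her18}}]\label{thm:Her}
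If $F\subset N$ is incompressible and norm-minimizing, with no sphere components, then all $\ell^2$-Betti numbers of each component of $(V,\partial_+V)$ and of $(V,\partial_-V)$ vanish.
\end{theorem}

For a group $\Pi$ and a homomorphism $\psi\colon\Pi\to\Z$, the \emph{Novikov ring} $\Nov{\Pi}{\psi}$ consists of the formal rational sums of elements of $\Pi$ which have only finitely many terms below any given value of $\psi$.

\begin{theorem}[Kielak {\cite[Theorem 5.2]{Kie20}}]\label{thm:Kie}
Let $\Pi$ be a finitely generated RFRS group. Let $C_*$ be a bounded complex of finitely generated free $\Q\Pi$-modules whose $\ell^2$-Betti numbers all vanish. There are a finite-index subgroup $\Pi'$ and a homomorphism $\psi\colon\Pi'\to\Z$ such that $\Nov{\Pi'}{\pm\psi}\otimes_{\Q\Pi'}C_*$ is acyclic for both signs.
\end{theorem}

Kielak phrases the hypothesis equivalently as acyclicity over the Linnell skew field. He obtains a nonempty symmetric open set of real characters, and we have rescaled a rational one.

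\begin{theorem}[Sikorav, see \cite{Kie20}; Stallings \cite{Sta62}]\label{thm:Sik}
If $0\ne\xi\in H^1(N;\Z)$ and $H_1(G;\Nov{G}{\pm\xi})=0$ for both signs, then $\ker\xi$ is finitely generated, and so $\xi$ is a fibration class.
\end{theorem}

\subsection{End-periodic homeomorphisms}\label{sec:ep}
We follow \cite[\S2]{Whi24} for end-periodic homeomorphisms, junctures, Handel--Miller laminations and subsurface projections. Let $\Sigma$ be a component of $\partial\Mf$. The suspension flow identifies the corresponding end of $M_f$ with $\Sigma\times[0,\infty)$ or $\Sigma\times(-\infty,0]$, in such a way that the fibration $u\colon M_f\to\R/\Z$ takes the form
\begin{equation}\label{eq:spiral}
u(z,s)=u_0(z)+s.
\end{equation}
The map $u_0\colon\Sigma\to\R/\Z$ is homotopically nontrivial, and moving the section $s=0$ replaces it by any homotopic map. By perturbing a harmonic representative, we may take $u_0$ to be a Morse function all of whose critical points are saddles.

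\section{Setup and plan of the paper}

\subsection{Setup}
We work with the following compact model for a fibered open manifold.

\begin{definition}\label{def:stair}
Let $n\ge3$, and let $A_i$, for $i\in\Z/n$, be nonempty compact oriented surfaces with no closed components. Suppose that for each $i$ one of $A_i$, $A_{i+1}$ is embedded in the interior of the other, preserving orientation. Call the smaller surface $B_i$ and the closure of the difference $U_i$. We require that every component of $U_i$ meets both $\partial A_i$ and $\partial A_{i+1}$. The associated \emph{staircase} is the $3$-manifold
\begin{equation}\label{eq:stair}
W=\bigcup_{i\in\Z/n}\Big(A_i\times[2i,2i+1]\ \cup\ B_i\times[2i+1,2i+2]\Big),
\end{equation}
where the second coordinate is taken modulo $2n$.
\end{definition}

We call $A_i\times[2i,2i+1]$ a \emph{slab}. We identify $A_i$ with the middle surface of its slab, co-oriented upward, and call it a \emph{level}. Write $A=\bigcup A_i$. The \emph{class} of the staircase is the class $\phi\in H^1(W;\Z)$ dual to any one level.

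The condition on $U_i$ means that, from any point of $\partial A$, one can climb or descend indefinitely within $\partial W$. In particular $\phi\ne0$. We can \emph{repeat} a level, by inserting a copy which differs from it by a collar. This does not change $(W,\phi)$.

\subsection{Overview}
All of our theorems come from the following proposition.

\begin{proposition}[Extending a staircase]\label{prop:main}
Let $H<G$ be geometrically finite, and suppose that $W=W_H$ is a staircase with levels $A$ and class $\phi$. There are a finite cover $N'$ of $N$, an embedding $W\subset N'$ inducing an inclusion $H<\pi_1N'$, a fibration class $\xi$ of $N'$, and a closed surface $F\subset N'$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\xi|_W=\phi$;
\item $F$ is adapted to $\xi$, and $F\cap W=A$ as co-oriented surfaces;
\item each component of $F$ meets $W$ in a connected or empty set, and the same holds for their lifts to $\HH^3$.
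\end{enumerate}
\end{proposition}

Here is the idea. Agol starts from a norm-minimizing surface $F$ and removes the non-product part $\Gamma$ of its complement, using cohomology classes of deeper and deeper covers. We may only use covers to which $H$ lifts, so we take them from the quotient by the normal closure of $H$. This works if $\pi_1\Gamma$ injects into the quotient and the quotient is virtually RFRS.

To arrange both, we enlarge $W$. We attach $1$-handles along its boundary, and then extend its levels to a closed surface $F$. The result $\hat W$ is built from products, so we may take $\Gamma$ to be its exterior in a finite cover. The handles are placed so that $\partial\hat W$ stays $\pi_1$-injective when $W$ is collapsed to a point. The quotient is then a graph of groups to which Theorem \ref{thm:comb} applies.

\subsection{Plan of the paper}
Section \ref{sec:stair} shows that a fibered cover has a staircase as its core. Section \ref{sec:enlarge} gives two ways to enlarge a geometrically finite subgroup within $G$, and Section \ref{sec:hatW} uses them to build $\hat W$. Proposition \ref{prop:main} is proved in Section \ref{sec:cover}. Section \ref{sec:proofs} deduces Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}. In Section \ref{sec:examples} we apply the proposition to explicit staircases to obtain Theorems \ref{thmD} and \ref{thmE}.

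\section{From fibrations to staircases}\label{sec:stair}

\begin{lemma}\label{lem:saddle}
Let $W$ be a compact connected $3$-manifold with nonempty boundary. Let $u\colon W\to\R/\Z$ be a submersion such that $u|_{\partial W}$ is a Morse function with only saddles. Then $W$ is a staircase with class $[u]$, whose levels are fibers of $u$.
\end{lemma}

\begin{proof}
After a small isotopy of $\partial W$ the critical values are distinct. Choose at least three regular values, with at most one critical value between consecutive ones. Near a critical point, $W$ is one side of the graph $u=z_1^2-z_2^2$. So of two consecutive fibers, one is obtained from the other by adding a collar and at most one band. The difference consists of annuli and at most one pair of pants, and each of these meets both boundaries. A closed component of a fiber would persist through all of these changes and sweep out all of $W$, so there is none.
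\end{proof}

\begin{lemma}\label{lem:stairhandle}
Suppose that $W$ is obtained from a possibly disconnected staircase $W_0$ by attaching $1$-handles, and that $\phi\in H^1(W;\Z)$ restricts to the class of $W_0$. Then $W$ is a staircase with class $\phi$.
\end{lemma}

\begin{proof}
It is enough to treat one handle. Every component of $\partial W_0$ meets $\partial A_0$, so we may slide the feet until the handle is a thickened band $b$ attached to $A_0$. The class dual to $A_0\cup b$ differs from $\phi$ by a multiple of the class dual to the co-core. Dragging one foot along a path in $\partial W_0$ which climbs or descends through $n$ levels changes this multiple by $\pm1$. So we may take the multiple to be zero. Now replace the level $A_0$ by the three levels $A_0$, $A_0\cup b$, $A_0$, adding a collar to the middle one.
\end{proof}

\begin{proposition}\label{prop:stair}
Let $H<G$ be geometrically finite and let $\phi$ be a fibration class of $M=\HH^3/H$. Then $W_H$ is a staircase with class $\phi$.
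\end{proposition}

\begin{proof}
If $W_H$ is a handlebody, it is obtained by attaching $1$-handles to a solid torus on which $\phi\ne0$. This solid torus is a staircase whose levels are unions of disks, and Lemma \ref{lem:stairhandle} applies. Otherwise $W_H$ is obtained by attaching $1$-handles to finitely many pieces with incompressible boundary, none of them a ball. By Lemma \ref{lem:stairhandle}, and by repeating levels, it suffices to show that each such piece $W_0\subset M$ is a staircase with class $\phi|_{W_0}$.

Let $S$ be a fiber. Its components are noncompact, so they have free fundamental groups. Isotope $W_0$ so that $\partial W_0$ meets $S$ transversely in as few curves as possible. Cutting along $S$ turns $\partial W_0$ into an incompressible surface $U\subset S_0\times[0,1]$, where $S_0\subset S$ is a large compact subsurface. No component of $U$ is closed, since a closed surface group is not free. A component with boundary on only one of $S_0\times\{0\}$, $S_0\times\{1\}$ would be parallel into it \cite[\S3]{Wal68}, contradicting minimality. So every component meets both.

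We now put $U$ in the position of Roussarie and Thurston, using minimal surfaces as in Hass \cite{Has86}. Give $S_0$ a metric with geodesic boundary, and $S_0\times[0,1]$ the product metric. The incompressible surface $U$ is isotopic, relative to its boundary, to an embedded surface of least area \cite{HS88}. On each component the height is a nonconstant harmonic function. It has no critical points on the boundary, and near an interior critical point it has the form $\mathrm{const}+\mathrm{Re}\,z^k$. After a small perturbation all of its critical points are saddles. Regluing along $S$ and applying Lemma \ref{lem:saddle} completes the proof.
\end{proof}

\section{Enlarging geometrically finite subgroups}\label{sec:enlarge}

Both of our operations are Klein--Maskit combinations \cite{Mas88}, which we use in the following form. Suppose that a compact connected manifold with nonempty boundary is locally modeled on $\HH^3\cup S^2$, with transition maps in $G$. Then its interior is complete and covers $N$, and the manifold is the Kleinian manifold of a geometrically finite subgroup of $G$.

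Let $W'$ be obtained by attaching something to the boundary of $W_H$. We say that $W'$ is \emph{realized in $G$} if it is homeomorphic to $W_{H'}$ for a geometrically finite $H'<G$ containing $H$, with $W_H\subset W'$ inducing the inclusion $H<H'$.

\begin{lemma}\label{lem:handles}
Let $H<G$ be geometrically finite. Any orientable manifold obtained by attaching $1$-handles to $W_H$ is realized in $G$.
\end{lemma}

\begin{proof}
It is enough to treat one handle. We may take its feet to be the images of small round disks $D,D'\subset\Omega(H)$, whose half-spaces embed disjointly in $W_H$. Pairs of fixed points of elements of $G$ are dense in $S^2\times S^2$, so some $g\in G$ maps the exterior of $D$ into $D'$. Shrink $D'$ to be the image. Remove the two half-spaces from $W_H$ and glue their boundary planes by $g$.
\end{proof}

The second operation needs a closed surface which contains a given curve with degree one and has a thin limit set. For $1\ne a\in G$ with fixed points $a^\pm$, the Kleinian manifold $W_{\langle a\rangle}$ is a solid torus. A \emph{crescent} for $a$ is the preimage in $S^2\setminus\{a^\pm\}$ of an open regular neighborhood in $\partial W_{\langle a\rangle}$ of a longitude.

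\begin{lemma}\label{lem:thin}
Let $C$ be a crescent for $a$. There is a quasi-Fuchsian closed surface subgroup $J<G$ with $a\in J$ and $\Lambda(J)\subset C\cup\{a^\pm\}$.
\end{lemma}

\begin{proof}
Let $\alpha\subset C$ be the preimage of the longitude, which is an $a$-invariant open arc. By Theorem \ref{thm:KM}, we can cover $\alpha$ by finitely many $\langle a\rangle$-orbits of quasi-Fuchsian disks which meet $\alpha$ and have closure in $C$. Discard those which are not maximal under inclusion. If two of the remaining disks meet, then so do their boundaries. Hence the union $K$ of their boundaries is connected. Write $K=\langle a\rangle\cdot\bigcup_i\Lambda(Q_i)$, for finitely many quasi-Fuchsian groups $Q_i$.

The set $C^*=S^2\setminus(C\cup\{a^\pm\})$ is connected, with compact quotient by $\langle a\rangle$. Cover it by the $\langle a\rangle$-orbits of finitely many quasi-Fuchsian disks $E_k$ whose closures miss $K$. Write $\partial E_k=\Lambda(Q'_k)$.

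By Observation \ref{obs:cosets}, the elements $g$ for which some $g\,\partial E_k$ meets some $\Lambda(Q_i)$ form finitely many double cosets $Q_igQ'_k$. None of these meets $\langle a\rangle$, so none of the sets $\langle a\rangle Q_igQ'_k$ contains the identity. By Theorem \ref{thm:sep}, a finite-index normal subgroup $G_0$ misses all of these sets. Then $G'=\langle a\rangle G_0$ misses all of the double cosets, and therefore
\[gK\cap g'\,\partial E_k=\emptyset\qquad\text{for all } g,g'\in G' \text{ and all } k.\]

Let $J_0<G'$ be generated by $a$ and the groups $Q_i\cap G'$. Each generator takes $K$ to a set which meets $K$, so $J_0K$ is connected. It misses each circle $a^m\partial E_k$ and contains $K$, so it misses each open disk $a^mE_k$. It is also an invariant subset of $\Lambda(J_0)$, hence dense in it. Thus $\Lambda(J_0)$ is connected and disjoint from $C^*$.

In particular $J_0$ is geometrically finite, and the component $D$ of $\Omega(J_0)$ which contains $C^*$ is simply connected and $a$-invariant. Let $J$ be the stabilizer of $D$ in $J_0$. It is the fundamental group of the closed surface $D/J\subset\partial W_{J_0}$. It is geometrically finite, hence quasi-Fuchsian, and $\Lambda(J)\subset\Lambda(J_0)$.
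\end{proof}

\begin{lemma}\label{lem:pages}
Let $H<G$ be geometrically finite, and consider finitely many disjoint simple closed curves $a\subset\partial W_H$, none of them null-homotopic in $W_H$. For each $a$ there is a closed surface $F_a$ of genus at least two, with a nonseparating simple closed curve $a'$, such that the following manifold is realized in $G$: attach each $F_a\times[0,1]$ to $W_H$, by gluing an annular neighborhood of $a'$ in $F_a\times\{0\}$ to one of $a$ in $\partial W_H$.
\end{lemma}

\begin{proof}
Let $T$ be a regular neighborhood of $a$ in $W_H$, and write $a$ also for a corresponding element of $H$. The solid torus $T$ lifts to $(\HH^3\cup\Omega(H))/\langle a\rangle\subset W_{\langle a\rangle}$, where it is a regular neighborhood of a longitude. The closure $T^*$ of its complement in $W_{\langle a\rangle}$ is a regular neighborhood of a parallel longitude.

Apply Lemma \ref{lem:thin} to the crescent determined by $T\cap\partial W_{\langle a\rangle}$. Then $T^*$ is a compact subset of $(\HH^3\cup\Omega(J))/\langle a\rangle$, which covers $W_J$. Since $\langle a\rangle$ is separable, we may replace $J$ by a finite-index subgroup containing $a$ so that $T^*$ embeds in $W_J\cong F_a\times[0,1]$. There it is a regular neighborhood of an essential simple closed curve $a'$ in the boundary. After a further double cover, if necessary, $a'$ is nonseparating.

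Remove $T$ from $W_H$ and $T^*$ from $W_J$, and glue what remains along the common frontier annulus. The two pieces lie on opposite sides of this annulus, so their geometric structures fit together. Removing $T$ and $T^*$ does not change the topology of either piece. Doing this for all of the curves at once gives the required manifold.
\end{proof}

\section{Construction of the closed surface}\label{sec:hatW}

In this section and the next, $W=W_H$ is a staircase as in \eqref{eq:stair}.

\begin{proposition}\label{prop:hatW}
There are a geometrically finite subgroup $\hat H<G$ containing $H$, a compact core $\hat W$ of $\HH^3/\hat H$, and an embedding $W\subset\hat W$ inducing the inclusion, with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item We have
\[\hat W=\bigcup_{i\in\Z/n}\Big(F_i\times[2i,2i+1]\ \cup\ B'_i\times[2i+1,2i+2]\Big).\]
Here $F_i$ is a closed oriented surface whose components have genus at least two. The compact surface $B_i'$ has no closed components, and is embedded in $F_i$ and in $F_{i+1}$ by $\pi_1$-injective, orientation-preserving maps.
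\item Identify $F_i$ with the middle surface of its slab, and let $F=\bigcup F_i$. Then $F\cap W=A$. Each component of $F$ meets $W$ in a connected set. In the universal cover of $\hat W$, each lift of such a component meets each lift of $W$ in a connected or empty set.
\item The group $\bar H=\hat H/\ncl{H}$ is hyperbolic and virtually special. The fundamental group of each component of $\partial\hat W$ is a closed hyperbolic surface group, and it injects into $\bar H$ with quasiconvex image.
\end{enumerate}
\end{proposition}

\subsection{Attaching handles}
In each component of $U_i$, choose disjoint arcs which run from $\partial A_i$ to $\partial A_{i+1}$ and cut the component into a disk. This is possible because the component meets both boundaries. Replace each arc by a \emph{pair} of parallel copies. The arcs now cut $U_i$ into disks, and the two sides of any arc lie on different disks.

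Isotope the embedding of the smaller of $A_i$, $A_{i+1}$ by pushing a finger along each arc, until it touches the boundary of the larger surface along an interval $I\subset\partial A_i\cap\partial A_{i+1}$. This does not change the pair $(W,A)$. We arrange that the intervals in $\partial A_i$ coming from $U_{i-1}$ are disjoint from those coming from $U_i$. Each interval $I$ coming from $U_i$ determines a disk
\[I\times[2i,2i+3]\subset\partial W,\]
which we call a \emph{foot}. The feet are pairwise disjoint.

Call the part of $\partial W$ between the annuli $\partial A_i\times[2i,2i+1]$ and $\partial A_{i+1}\times[2i+2,2i+3]$ the $i$th \emph{layer}. The feet cut each layer into disks, which we call \emph{polygons}. The foot above meets the polygons in four \emph{sides}. These are its bottom $I\times\{2i\}$ in layer $i-1$, its top $I\times\{2i+3\}$ in layer $i+1$, and the two arcs $\partial I\times[2i+1,2i+2]$ in layer $i$. Since $n\ge3$ and the arcs were doubled, we have:
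\begin{equation}\label{eq:polygons}
\text{\emph{the four sides of a foot lie on four different polygons.}}
\end{equation}
Each polygon contains at least two sides, because its boundary passes from one level to the next and back.

For each pair of parallel arcs in $U_i$, take a band $b$. Attach it orientably, along the two corresponding intervals, to each of $A_i$, $B_i$ and $A_{i+1}$. Call the resulting surfaces $A_i'$ and $B_i'$, and let $W'$ be built from them by formula \eqref{eq:stair}. Then $W'$ is obtained from $W$ by attaching the $1$-handles $b\times[2i,2i+3]$ along the feet. By Lemma \ref{lem:handles} it is realized in $G$. Both ends of a band are attached to the same component, so the components of $A_i'$ correspond bijectively to those of $A_i$.

Collapsing $W$ to a point and each handle to an edge maps $W'$ onto a rose $R$. The half-edges of $R$ correspond to the feet. Let $L$ be the closure of the complement in $\partial W'$ of the annuli $\partial A'_i\times[2i,2i+1]$. It is the union of the polygons and of four strips along each handle, attached along the sides. So $L$ is a thickening of a graph $\mathcal G$ with a vertex for each polygon and an edge for each strip. Each strip joins polygons of the same layer.

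By \eqref{eq:polygons}, the induced map $\mathcal G\to R$ is an immersion. Every vertex of $\mathcal G$ has valence at least two, so each boundary curve of $L$ traces a nonconstant immersed loop in $\mathcal G$. Consequently \emph{each curve of $\partial A_i'$ traces a nonconstant immersed loop in $R$}. In particular, none of these curves is null-homotopic in $W'$.

\subsection{Closing up the levels}
Apply Lemma \ref{lem:pages} to $W'$ and all of the curves $a\subset\partial A'_i$, using the annuli $a\times[2i,2i+1]$. Take the double cover of the resulting manifold which is trivial over $W'$, and which over $F_a$ is given by intersection number modulo two with $a'$. It contains two copies of $W'$, and we identify $W'$ with the first. The double cover of $F_a$ consists of two copies of $F_a\cut a'$, each running from one copy of $W'$ to the other.

Let $\hat W$ be the union of the following pieces of this double cover:
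\begin{itemize}
\item the first copy of $W'$;
\item for each $a$, the product with $[0,1]$ of a regular neighborhood of one copy of $F_a\cut a'$, large enough to contain both gluing annuli;
\item the slabs of the second copy of $W'$.
\end{itemize}
The two copies of the $i$th slab and the products joining them form an interval bundle over a closed surface $F_i$. This surface consists of two copies of $A_i'$, joined by the surfaces $F_a\cut a'$. It can be oriented so that the two copies of $A_i'$ have opposite orientations. Hence the bundle is a product, and $\hat W$ has the form stated in (1).

Write $F_i=A'_i\cup P_i$, where $A_i'$ is the first copy and $P_i$ is the rest. Each component of $P_i$ has positive genus and nonempty boundary. No component of $A'_i$ is a disk, so each component of $F_i$ has genus at least two.

\begin{proof}[Proof of Proposition \ref{prop:hatW}(1) and (2)]
Every component of $A'_i\setminus B_i'$ reaches $\partial A_i'$. So every component of $F_i\setminus B_i'$ contains the interior of a component of $P_i$, and has positive genus. Hence $B'_i$ is $\pi_1$-injective in $F_i$, and likewise in $F_{i+1}$.

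It follows that the surfaces $A_i'$ are $\pi_1$-injective in $W'$. The frontier of $\hat W$ in the double cover consists of copies of these surfaces and of $\pi_1$-injective vertical annuli. Thus $\hat H=\pi_1\hat W$ injects into $G$. It is a finitely generated subgroup of a geometrically finite group, so it is geometrically finite. After pushing $\hat W$ into the interior, it lifts to a compact core of $\HH^3/\hat H$. This proves (1).

By construction $F\cap W=A$, and each component of $F$ contains one component of $A$. The submanifold $W'$ is cut off from the rest of $\hat W$ by $\pi_1$-injective annuli, each meeting $F$ in its core curve. Their lifts separate the universal cover. So a path in a lift $\tilde F$ which leaves a lift $\tilde W'$ can return only through the line by which it left, and $\tilde F\cap\tilde W'$ is connected or empty. The same argument applies to $W\subset W'$, since each foot meets each $F_i$ in at most one arc.
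\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hatW}(3)]
Let $Z$ be the $2$-complex obtained by attaching the surfaces $P_i$ to $R$ along the immersed loops found above. By van Kampen's theorem, $\pi_1Z=\bar H$. This expresses $\bar H$ as a bipartite graph of free groups with infinite cyclic edge groups. The boundary subgroups of a component of $P_i$ form a malnormal family, so no nontrivial element fixes a path of length three in the Bass--Serre tree. By Theorem \ref{thm:comb}, $\bar H$ is hyperbolic and virtually special.

Give the edges of $R$ length one. Give each $P_i$ a hyperbolic metric with geodesic boundary of matching lengths. A small neighborhood in $Z$ of a point of $R$ is a star in $R$ together with finitely many hyperbolic half-disks, each glued along its diameter to a segment of the star. So $Z$ is locally CAT$(-1)$ \cite[Chapter II.11]{BH99}. In such a neighborhood, the union of a substar with some of the half-disks whose diameters it contains is convex.

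The surface $\partial\hat W$ is the union of $L$ and two copies of each $P_i$. No component of $L$ is a disk, so each component of $\partial\hat W$ has negative Euler characteristic. Collapsing $L$ to $\mathcal G$ is a homotopy equivalence from $\partial\hat W$ to a complex $Z_\partial$, and the homomorphisms in question are induced by the evident map $Z_\partial\to Z$.

We claim that this map is a local isometric embedding. This is clear away from $\mathcal G$. Near a point of $\mathcal G$, the complex $Z_\partial$ is again a star with half-disks attached. The star embeds, because $\mathcal G\to R$ is an immersion. The relevant component of $L$ lies in a single layer $i$. Its boundary consists of top edges of the annuli over $\partial A_i'$ and bottom edges of those over $\partial A_{i+1}'$, so it involves each curve of $\bigcup_j\partial P_j$ at most once. Hence distinct half-disks map to distinct half-disks. The neighborhood therefore embeds with convex image, proving the claim.

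By \cite[Proposition II.4.14]{BH99}, each component of $Z_\partial$ is $\pi_1$-injective in $Z$, and its universal cover embeds isometrically in that of $Z$. Its fundamental group is therefore quasiconvex.
\end{proof}

\section{Construction of the fibered cover}\label{sec:cover}

\subsection{Making the surface norm-minimizing}

\begin{lemma}\label{lem:taut}
There is a finite cover $N_1=\HH^3/G_1$ of $N$, with $\hat H<G_1$, such that $\hat W$ embeds in $N_1$, the subgroup $\hat H$ is malnormal in $G_1$, and $F$ is norm-minimizing in $N_1$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:hatW}(1), $\hat H$ is the fundamental group of a graph of groups. Its vertex groups come from the components of $F$, and its edge groups from the components of the $B_i'$. Let each vertex group act on the circle as a Fuchsian group, compatibly with the orientation of $F$.

For a component $B$ of $B_i'$, the two resulting actions of $\pi_1B$ both uniformize the interior of $B$, with the same orientation and with no cusps. They are therefore conjugate in $\Homeo^+(S^1)$. Conjugate the vertex actions so that they agree along a maximal tree, and send the stable letters to the remaining conjugating maps. This defines an action of $\hat H$ on the circle whose Euler class takes the value $\pm\chi(F)$ on $F$.

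By Lemma \ref{lem:handles}, $\hat H$ is a free factor of a geometrically finite group $H^+<G$ whose Kleinian manifold has connected boundary. Extend the action to $H^+$, and set $M^+=\HH^3/H^+$. The Milnor--Wood inequality \cite{Woo71} gives
\begin{equation}\label{eq:MW}
|\chi(F')|\ge|\chi(F)|
\end{equation}
for every closed surface $F'\to M^+$ which is homologous to $F$ and has no sphere components.

Choose $D$ with the following property: if a closed hyperbolic surface $F'$ has $|\chi(F')|\le|\chi(F)|$ and systole at least that of $N$, then the diameters of its components sum to at most $D$. Let $C_r$ be the closed $r$-neighborhood of the convex core of $M^+$, and choose $r_0>0$ so that $C_{r_0}$ contains the image of $\hat W$. By separability, $C_{r_0+D+1}$ embeds in a finite cover $N_0$ of $N$ which is covered by $M^+$.

We claim that \eqref{eq:MW} holds for every $\pi_1$-injective $F'\to N_0$ which is homologous to $F$ and has no sphere components. Suppose that $|\chi(F')|<|\chi(F)|$, and homotope $F'$ to a pleated surface. By the choice of $D$, it misses $\partial C_r$ for some $r\in(r_0,r_0+D+1)$. Since $\partial C_r$ is connected, the Mayer--Vietoris sequence shows that
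\[H_2(C_r)\oplus H_2(N_0\setminus\operatorname{int}C_r)\longrightarrow H_2(N_0)\]
is injective. So the union of the components of $F'$ lying in $C_r$ is homologous to $F$ within $C_r$. This contradicts \eqref{eq:MW} in $M^+$ and proves the claim.

The last step is standard; compare \cite{HW09}. By Observation \ref{obs:cosets}, the elements $g\notin\hat H$ with $\hat H\cap g\hat Hg^{-1}\ne1$ lie in finitely many double cosets of $\hat H$. By separability, there is a finite-index subgroup $G_1<\pi_1N_0$ which contains $\hat H$, misses these double cosets, and for which $\hat W$ embeds in $N_1$. An incompressible norm-minimizing representative of $[F]$ in $N_1$ projects to $N_0$, where the claim applies to it. So $F$ is norm-minimizing.
\end{proof}

\subsection{Killing the subgroup}
Let $\Gamma=N_1\setminus\operatorname{int}\hat W$, with components $\Gamma_j$. Let
\[q\colon G_1\longrightarrow\bar G=G_1/\ncl{H}\]
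be the quotient map.

\begin{lemma}\label{lem:quotient}
The group $\bar G$ is virtually RFRS, and each $\pi_1\Gamma_j$ injects into $\bar G$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:hatW}(3), $\partial\hat W$ is $\pi_1$-injective in $\hat W$, hence in $N_1$. It splits $G_1$ as a bipartite graph of groups, with vertex groups $\hat H$ and $\pi_1\Gamma_j$. The edge groups are finitely generated subgroups of $\hat H$, so they are quasiconvex in $G_1$. Hence so are the vertex groups, which are therefore hyperbolic and virtually special.

The edge groups inject into $\bar H$ with quasiconvex image. So $\bar G$ is the fundamental group of the same graph of groups with $\hat H$ replaced by $\bar H$. In particular $\pi_1\Gamma_j$ injects.

Since $\hat H$ is malnormal in $G_1$, no nontrivial element fixes two distinct edges at a $\Gamma_j$-vertex of the Bass--Serre tree of $G_1$. This is a property of $\pi_1\Gamma_j$ and its edge groups alone, so it also holds in the tree of $\bar G$. The splitting of $\bar G$ is therefore acylindrical. By Theorem \ref{thm:comb}, $\bar G$ is virtually special, hence virtually RFRS.
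\end{proof}

\subsection{Finding the fibration}

\begin{lemma}\label{lem:fiber}
There are a finite cover $N_2=\HH^3/G_2$ of $N_1$, with $H<G_2$, and a class $\psi\in H^1(N_2;\Z)$ vanishing on $H$, with the following property. If $\eta$ is dual to the preimage of $F$ in $N_2$, then $m\eta+\psi$ is a fibration class for all large integers $m$.
\end{lemma}

\begin{proof}
Identify $V=N_1\cut F$ with the complement of the open slabs of $\hat W$. It is the union of $\Gamma$ and the products $B_i'\times[2i+1,2i+2]$. Put $\partial_\pm\Gamma=\Gamma\cap\partial_\pm V$. By excision, for any local coefficients on $V$,
\begin{equation}\label{eq:excision}
H_*(V,\partial_\pm V)\cong H_*(\Gamma,\partial_\pm\Gamma).
\end{equation}
The same holds in any cover. The components of $\Gamma$ are $\pi_1$-injective, so Theorem \ref{thm:Her} shows that the $\ell^2$-Betti numbers of each pair $(\Gamma_j,\partial_\pm\Gamma_j)$ vanish.

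Take the rational cellular chain complexes of the universal covers of all of these pairs, for both signs. Induce them to $\bar G$, using Lemma \ref{lem:quotient}, and let $C_*$ be the direct sum. Its $\ell^2$-Betti numbers vanish. Restrict it to a finite-index RFRS subgroup and apply Theorem \ref{thm:Kie}. We obtain a finite-index subgroup $\bar G_2<\bar G$ and $\psi\colon\bar G_2\to\Z$ such that $C_*$ is acyclic over $\Nov{\bar G_2}{\pm\psi}$. Put $G_2=q^{-1}(\bar G_2)$, and write $\psi$ also for $\psi\circ q$. Since $q(H)=1$, we have $H<G_2$ and $\psi|_H=0$.

Over $\Q\bar G_2$, the complex $C_*$ is the sum of the complexes induced from the pairs $(\Gamma',\partial_\pm\Gamma')$, where $\Gamma'$ runs over the components of the preimage of $\Gamma$ in $N_2$. For $Q=\pi_1\Gamma'$, restriction of supports exhibits $\Nov{Q}{\psi}$ as a direct summand of the $\Q Q$-module $\Nov{\bar G_2}{\psi}$. So the chain complex of $(\Gamma',\partial_\pm\Gamma')$ is acyclic over $\Nov{Q}{\psi}$. Being bounded and free, it is contractible, and so it stays acyclic over any larger ring. Now let $V'$ be a component of the preimage of $V$. By \eqref{eq:excision},
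\begin{equation}\label{eq:contract}
\text{the chain complex of $(V',\partial_\pm V')$ is contractible over $\Nov{\pi_1V'}{\psi}$.}
\end{equation}
The same holds with $-\psi$ in place of $\psi$.

Give $N_2$ a finite cell structure in which the preimage of $F$ is a subcomplex. The lifts of $F$ cut $\HH^3$ into regions. Number these by integers, so that the number rises by one when a lift of $F$ is crossed positively. Say that an open cell \emph{belongs} to the region containing it or, if it lies in a lift of $F$, to the region on the positive side. Let $\nu(\sigma)$ be the number of the region to which $\sigma$ belongs, so that $\nu(g\sigma)=\nu(\sigma)+\eta(g)$.

The cellular boundary map splits as $\partial=\partial_0+\partial_1$, where $\partial_0$ records the faces belonging to the same region and $\partial_1$ raises $\nu$ by one. The cells belonging to one region, with differential $\partial_0$, form the chain complex of the universal cover of a pair $(V',\partial_+V')$. For each $V'$, fix one region covering it, orbit representatives $\sigma$ for the cells belonging to this region, and a chain contraction given by \eqref{eq:contract}.

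Let $\xi=m\eta+\psi$. It agrees with $\psi$ on each $\pi_1V'$, so these contractions induce an operator $c$ on
\[D_*=\Nov{G_2}{\xi}\otimes_{\Q G_2}C_*(\HH^3;\Q)\]
with $\partial_0c+c\,\partial_0=1$. Thus
\[\partial c+c\,\partial=1+E,\qquad\text{where } E=\partial_1c+c\,\partial_1.\]
Define the \emph{height} of a cell $g\sigma$ to be $m\,\nu(g\sigma)+\psi(g)$. This differs from $\xi(g)$ by a bounded amount, so $D_*$ consists of the formal sums of cells with finitely many terms below any given height. The operator $E$ raises $\nu$ by one, and lowers $\psi$ by at most a constant which does not depend on $m$. For large $m$ it therefore raises height by at least one, and $1+E$ is invertible by the geometric series. An invertible chain map of $D_*$ is then null-homotopic, so $D_*$ is acyclic.

Reversing the co-orientation of $F$ and the sign of $\psi$ gives the same conclusion for $-\xi$. Finally $\xi|_H=mn\phi\ne0$, so Theorem \ref{thm:Sik} applies.
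\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
The manifold $N_2$ has finitely many fibered cones. By Lemma \ref{lem:fiber}, one of them contains $\eta+\psi/m$ for infinitely many $m$, so its closure contains $\eta$. The preimage of $F$ in $N_2$ is norm-minimizing, by Lemma \ref{lem:taut} and Gabai's theorem on finite covers \cite[Corollary 6.13]{Gab83}. It is therefore adapted to the classes in this cone.

Fix one such $m$. The rational class $\xi=(m\eta+\psi)/mn$ lies in the cone and restricts to $\phi$ on $H$. Let $N'$ be the finite cover associated to $\xi^{-1}(\Z)<G_2$. This subgroup contains $H$, and $\xi$ pulls back to a fibration class of $N'$. Lift $W\subset N_1$ to $N'$, and replace $F$ by its full preimage. Then (i) and (ii) hold, and (iii) follows from Proposition \ref{prop:hatW}(2).
\end{proof}

\section{Transverse surfaces and proofs of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}}\label{sec:proofs}

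A \emph{spiraling collar} in a staircase $W$ is a $\pi_1$-injective product $\Sigma\times[0,1]\subset\operatorname{int}W$, with $\Sigma$ closed and connected of genus at least two, which meets $A$ in
\[\{(z,s): u_0(z)+s\in\Theta\},\]
co-oriented by increasing $u_0+s$. Here $u_0\colon\Sigma\to\R/\Z$ is a Morse function with only saddles, and $\Theta$ is a nonempty finite set of its regular values.

\begin{lemma}\label{lem:collar}
In Proposition \ref{prop:main}, suppose that $W$ contains a spiraling collar $\Sigma\times[0,1]$. Then $\Sigma$, co-oriented by increasing $s$, is adapted to $\xi$.
\end{lemma}

\begin{proof}
For each $\theta\in\Theta$, the surface $\{u_0+s=\theta\}$ is a graph over $\Sigma\cut u_0^{-1}(\theta)$. It has the same boundary as the annuli $u_0^{-1}(\theta)\times[0,1]$. Replacing each graph by these annuli turns $F$ into a closed co-oriented surface $F'$ with
\[[F]=[F']+|\Theta|\,[\Sigma],\qquad \chi(F)=\chi(F')+|\Theta|\,\chi(\Sigma).\]
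Since $u_0$ has no local extrema, its level curves are essential in $\Sigma$, and hence in $N'$. So $F'$ has no sphere components. Therefore $e([F'])\le-\chi(F')$ and $e([\Sigma])\le-\chi(\Sigma)$. As $e([F])=-\chi(F)$, both are equalities.
\end{proof}

The next lemma is the usual spinning construction; compare \cite[\S3]{LMT23}.

\begin{lemma}\label{lem:spin}
Let $\varphi$ be a flow on $N'$, and let $p\colon N'\to\R/\Z$ increase strictly along its flow lines. Let $\Sigma$ be a connected nonseparating transverse surface, of genus at least two, on which the class of $p$ is primitive. Then $N'\cut\Sigma=\Mf$, where $f$ is end-periodic and is the first return map to a ladder surface $S\subset N'\setminus\Sigma$. The surface $S$ can be chosen to agree with any given fiber of $p$ outside any given neighborhood of $\Sigma$.
\end{lemma}

\begin{proof}
Let $\Sigma\times[-\delta,\delta]$ be a thin collar swept out by the flow, with time coordinate $t$. Let $\beta(t)$ vanish near $t=\pm\delta$, be nondecreasing on each side of $0$, and tend to $+\infty$ as $t\to0^-$ and to $-\infty$ as $t\to0^+$. Extend it by zero. Then $p+\beta$ restricts to a covering of $\R/\Z$ on each flow line of $N'\setminus\Sigma$. So $N'\setminus\Sigma$ is the mapping torus of the first return map $f$ to any fiber $S$ of $p+\beta$. This fiber is connected, since the class is primitive on a parallel copy of $\Sigma$.

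In each half of the collar, $p+\beta$ has the form \eqref{eq:spiral} after reparametrizing the flow. There $S$ is a neighborhood of one end of a connected infinite cyclic cover of $\Sigma$, and $f$ acts as a generating deck transformation. The rest of $S$ is compact. Thus $S$ has two non-planar ends, one attracting and one repelling, and the compactification of $M_f$ is $N'\cut\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Combine Propositions \ref{prop:stair} and \ref{prop:main}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Use the coordinates of \S\ref{sec:ep} in each end of $M_f$, and let $W$ be the complement of the regions $|s|>2$. It is a compact core, homeomorphic to $\Mf$. The restriction of $u$ to $\partial W$ has only saddles, so by Lemma \ref{lem:saddle}, $W$ is a staircase whose levels are fibers of $u$. For a generic choice of levels, each region $0\le|s|\le1$ is a spiraling collar. Apply Proposition \ref{prop:main}. By Lemma \ref{lem:collar}, every component of $\partial W$, co-oriented by the suspension flow of $f$, is adapted to $\xi$. Hence so is $\partial W$, and Theorem \ref{thm:LMT} applies.

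If $f$ is strongly irreducible, let $N$ be the double of $(\Mf,s^*)$. The submanifold $\Mf\subset N$ lifts to an isometric embedding in $N'$. Its boundary is homotopic to $\partial W$, so it too is adapted to $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Choose a primitive class $\phi\in H^1(\Sigma;\Z)$. The cover $\Sigma\times\R$ of $N$ is the mapping torus of a generating deck transformation of the infinite cyclic cover of $\Sigma$ defined by $\phi$, and its fibration class is $\phi$. The proof of Theorem \ref{thmB} gives $N'$ and $\xi$ with $\xi|_\Sigma=\phi$, in which $\Sigma$ is embedded and adapted to $\xi$. In particular $[\Sigma]\ne0$, so $\Sigma$ is nonseparating. Now apply Theorem \ref{thm:LMT} and Lemma \ref{lem:spin}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dense}]
Assume (i). By separability we may suppose that $X$ is embedded in $N$. It then lifts to an embedded totally geodesic surface in the cover $N'$ of Theorem \ref{thmC}. This surface is adapted to $\xi$, which gives (ii). Moreover, $N'\cut X=\Mf$ has totally geodesic boundary $X\sqcup X$. It is therefore acylindrical, which is equivalent to $f$ being strongly irreducible (see \cite[\S3]{FKLL23} and \cite[\S1]{Whi24}). Its metric is $s^*$ by uniqueness. This gives (iii).

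Clearly (ii) implies (i) and (iii) implies (iv). Doubling shows that (iv) implies (i). By Fujii--Soma \cite{FS97}, the totally geodesic boundaries of compact hyperbolic $3$-manifolds are dense in $\mathcal M(\Sigma)$. By doubling again, they satisfy (i).
\end{proof}

\section{Examples}\label{sec:examples}

We now apply Proposition \ref{prop:main} to explicit staircases. The following lemma moves a component of a level into a fiber.

\begin{lemma}\label{lem:intofiber}
Let $\varphi$ and $p$ be as in Lemma \ref{lem:spin}, and let $F_0$ be a closed transverse surface. Let $Y\subset F_0$ be a compact connected subsurface on which the class of $p$ vanishes. There is a fibration $p'$, increasing strictly along flow lines and equal to $p$ outside a given collar of $F_0$, one of whose fibers contains a copy of $Y$ isotopic to $Y$ along flow lines in the collar.
\end{lemma}

\begin{proof}
Take a collar $F_0\times[-\delta,\delta]$ swept out by the flow. Let $\theta\colon N'\to\R/\Z$ wind once across it, monotonically, and vanish elsewhere. Put $p'=p+m\theta$. On $Y\times[-\delta,\delta]$, the map $p$ lifts to a real function, bounded in absolute value by some $C$. The corresponding lift of $p'$ is at most $C$ on $Y\times\{-\delta\}$ and at least $m-C$ on $Y\times\{\delta\}$. For an integer $m>2C$, one of its level sets is a graph over $Y$.
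\end{proof}

\subsection{Free subgroups}

\begin{proof}[Proof of Theorem \ref{thmD}]
The Kleinian manifold $W_H$ is a handlebody. Write it as $Y\times[0,1]$, for a compact surface $Y$. The staircase whose three levels are $Y$, a disk and a disk is obtained from $Y\times[0,1]$ by attaching a $1$-handle. By Lemma \ref{lem:handles} it is realized in $G$. Proposition \ref{prop:main} gives an adapted surface $F$ containing $Y$, with $\xi|_Y=0$. Now apply Theorem \ref{thm:LMT} and Lemma \ref{lem:intofiber}. For the last statement, take $H$ cyclic and $Y$ an annulus.
\end{proof}

\subsection{Large projections without short curves}

\begin{proof}[Proof of Theorem \ref{thmE}]
Embed $Y$ as an essential subsurface of a compact connected surface $Y^+$ with nonempty boundary, in which some nonseparating curve $b_+$ crosses a component $\gamma$ of $\partial Y$ essentially. Let $g$ be a pseudo-Anosov map of $Y$, or a Dehn twist if $Y$ is an annulus. Put $b_-=g^k(b_+)$. Then $d_Y(b_+,b_-)\to\infty$ as $k\to\infty$, uniformly over all surfaces containing $Y^+$ essentially \cite{MM99}. We will find a cover in which the projections of the negative and positive laminations lie within a universally bounded distance of those of $b_+$ and $b_-$, respectively. Taking $k$ large then proves the theorem.

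\smallskip\noindent\emph{The staircase.}
Let $A_\pm\subset Y^+$ be an annular neighborhood of $b_\pm$, and let $D$ be a disk. The cyclic sequence
\[Y^+\supset A_+\supset D\subset A_-\subset Y^+\]
defines a staircase with four levels. It is $Y^+\times[0,1]$ with a $1$-handle attached, so it is a handlebody. As in the proof of Theorem \ref{thmC}, the Kleinian manifold of $\pi_1\Sigma$ is a staircase with a spiraling collar and a primitive class. Repeat levels until the two staircases have equally many, repeating only $D$ in the first. Join them by a $1$-handle at the level $D$, as in Lemma \ref{lem:stairhandle}. The resulting staircase $W$ is the Kleinian manifold of $\pi_1\Sigma$ with $1$-handles attached, so it is realized in $G$.

Apply Proposition \ref{prop:main}. Let $F_0$, $F_+$ and $F_-$ be the components of $F$ containing $Y^+$, $A_+$ and $A_-$. By part (iii) they are distinct and disjoint from $\Sigma$. By Lemma \ref{lem:collar}, the surface $\Sigma\cup F_0\cup F_+\cup F_-$ is adapted to $\xi$. After an ambient isotopy it is transverse to a flow $\varphi$ as in Theorem \ref{thm:LMT}. Lemma \ref{lem:intofiber} gives a fiber of $N'$ containing $Y^+$, without changing the class on $\Sigma$. Lemma \ref{lem:spin} then gives a ladder surface which also contains $Y^+$. We use collars disjoint from each other and from $F_\pm$.

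We treat the two surfaces together. Let $S$ be either of them and let $f$ be its first return map. The mapping torus is $N'$ or $N'\setminus\Sigma$. Write its universal cover as $\tilde S\times\R$, with vertical flow lines, so that the preimage of $S$ is $\tilde S\times\Z$.

\smallskip\noindent\emph{Disjoint half-spaces.}
Fix lifts $\tilde Y\subset\tilde Y^+\subset\tilde S\times\{0\}$. Choose a lift $\tilde b\subset\tilde Y^+$ of $b_+$ which crosses a lift $\tilde\gamma\subset\partial\tilde Y$ of $\gamma$ essentially, and let $b$ generate its stabilizer. Then $\langle b\rangle\cap\pi_1Y=1$.

In the universal cover of $W$, a lift of the level $A_+$ lies directly above $\tilde b$, and its stabilizer is $\langle b\rangle$. Let $E$ be the lift of $F_+$ containing it. By Proposition \ref{prop:main}(iii), the planes $yE$, for $y\in\pi_1Y$, are distinct. Any two are joined by a path which descends from one to $\tilde Y^+$ and rises to the other, without crossing a lift of $F_+$. So each lies on the negative side of the others, and \emph{their positive sides are pairwise disjoint}.

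Choose a $b$-invariant line in $E$. Since $\pi_1S$ preserves the $\R$-coordinate, this line and all of its $\pi_1Y$-translates lie below some height $h$. Let $\beta\subset\tilde S$ be the vertical projection of the line. It is a $b$-invariant path, so it has the same endpoints at infinity as $\tilde b$.

\begin{claim}\label{claim:once}
Let $c\subset S$ be a closed curve disjoint from $F_+$, and let $j>h$ be an integer. Then each lift $\tilde c\subset\tilde S$ of $f^{-j}(c)$ meets at most one of the paths $y\beta$, for $y\in\pi_1Y$.
\end{claim}

Indeed, $\tilde c\times\{j\}$ covers $c$, so it misses every lift of $F_+$. If $\tilde c$ meets $y\beta$ at $z$, then the flow line through $z$ crosses $yE$ below height $j$. So $(z,j)$, and hence all of $\tilde c\times\{j\}$, lies on the positive side of $yE$. This can happen for only one $y$, which proves the claim.

\smallskip\noindent\emph{The laminations.}
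If $S$ is closed, take $c=b_+\subset Y^+$. The map $f$ is isotopic to a pseudo-Anosov map, so every Hausdorff limit of the geodesic representatives of $f^{-j}(c)$, as $j\to\infty$, contains $\lambda^-$. If $S$ is the ladder surface, let $c$ run over the components of a positive juncture far enough out to miss $F_+$. By definition, each leaf of $\Lambda^-$ is a limit of the geodesic representatives of the curves $f^{-j}(c)$ as $j\to\infty$.

Linking at infinity is an open condition, and linked paths meet. So in both cases Claim \ref{claim:once} shows that a lifted leaf crosses at most one $\pi_1Y$-translate of the axis of $b$. That is, each arc in the projection of the lamination to $Y$ crosses the arc of $\pi_Y(b_+)$ defined by $\tilde b$ at most once. Such arcs are a universally bounded distance apart.

It remains to see that these projections are nonempty. For $\lambda^-$ this holds because the lamination fills. Suppose that $Y$ missed $\Lambda^-$. Since $f$ is atoroidal, a representative of $\gamma$ would then be positively escaping \cite[\S2.5]{Whi24}. Thus $c=f^j(\gamma)$ would miss $F_+$ for large $j$. By Claim \ref{claim:once}, $\tilde\gamma$ would meet at most one translate of $\beta$. But it is linked with $\gamma^m\beta$ for every $m$, a contradiction.

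Reversing the flow, and using $b_-$ and $F_-$, gives the same conclusions for $\lambda^+$ and $\Lambda^+$. This completes the proof.
\end{proof}

\end{document}
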